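\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\textbf{Multiple Averages Along Polynomial Maps: Major Arcs and Pointwise Convergence}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a major arc lemma with polynomial bounds for multilinear averages over the integers in which each function moves along its own vector-valued polynomial map. We assume only that leading terms from different maps cannot cancel. The main input is a box norm estimate which holds for every polynomial pattern in $\Z^D$ and involves all of its coefficients. We give two applications. The first is the Furstenberg--Bergelson--Leibman conjecture on almost everywhere convergence for these averages of commuting transformations, with a polynomial bound on the number of fluctuations. This unifies and extends the convergence theorems of Bourgain, Mirek--Trojan and Kosz--Mirek--Peluse--Wan--Wright for bounded functions. The second is a polylogarithmic bound in the multidimensional polynomial Szemer\'edi theorem for all patterns built from linearly independent homogeneous polynomials.
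\end{abstract}

\section{Introduction}
\subsection{Background and motivation}
A \emph{system} is a probability space $(X,\mu)$ with a measure-preserving action $(T^a)_{a\in\Z^D}$. We write $T^af:=f\circ T^a$. The circle method has given almost everywhere convergence for two kinds of polynomial averages on a system. One is the average of Radon type
\begin{equation}\label{EqRadon}
\E_{n\in[N]^m}\,f(T^{R(n)}x),
\end{equation}
where $R:\Z^m\to\Z^D$ is a polynomial map. Bourgain \cite{Bou} and Mirek--Trojan \cite{MT} proved its convergence and the $L^p$ maximal inequality for $p>1$. The other is a multilinear average in which each function moves along a line.

\begin{theorem}[Kosz--Mirek--Peluse--Wan--Wright \cite{KMPWW}]\label{ThmKMPWW}
Let $p_1,\dots,p_k\in\Z[n]$ have distinct degrees and let $v_1,\dots,v_k\in\Z^D$. Then $\E_{n\in[N]}\prod_jf_j(T^{p_j(n)v_j}x)$ converges almost everywhere for all bounded $f_1,\dots,f_k$.
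\end{theorem}

\noindent The first bilinear cases were obtained by Krause, Mirek and Tao \cite{KMT}. Our subject is the average which is multilinear and of Radon type at once:
\begin{equation}\label{EqAverage}
A_N(f_1,\dots,f_k):=\E_{n\in[N]^m}\prod_{j=1}^kT^{R_j(n)}f_j .
\end{equation}
The Furstenberg--Bergelson--Leibman conjecture \cite[Section 5.5]{BL02} predicts that such averages converge almost everywhere, even for actions of nilpotent groups.

Theorem \ref{ThmKMPWW} rests on the degree-lowering method of Peluse and Prendiville \cite{Pel,PP}. This method needs two inputs. One is Gowers norm control. The other is a \emph{major arc lemma}, which says that an average modulated by a phase $e(\tau_x\cdot P(n))$ is small unless $\tau_x$ is close to a fraction with small denominator. Zhang \cite{Zh} pointed out that the existing major arc lemmas do not apply when a single function is moved by polynomials of different degrees. He proved one along the paraboloid, over finite fields and over $\mathbb R$, by a $TT^*$ argument which breaks down for the parabola. Over finite fields, He and Shao \cite{HS} have since obtained power-saving counts for vector polynomials with linearly independent coordinates.

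Over the integers, the general norm control available is that of Kravitz, Kuca and Leng \cite{KKL}, and it involves only leading coefficients. For a function moved along $(n,n^2)$ it gives no information in the first coordinate. We remove this obstacle.

\subsection{A general major arc lemma and pointwise convergence}
We call polynomial maps $R_1,\dots,R_k:\Z^m\to\Z^D$ \emph{independent} if
\[
\deg(\xi_1\cdot R_1+\dots+\xi_k\cdot R_k)=\max_j\deg(\xi_j\cdot R_j),\qquad\forall\,\xi_1,\dots,\xi_k\in\mathbb Q^D,
\]
where all constants have degree $0$. Our main result is the following.

\begin{theorem}\label{ThmPointwise}
Let $R_1,\dots,R_k$ be independent, and let $f_j\in L^{p_j}(\mu)$ with $\sum_j1/p_j<1$. Then $A_N(f_1,\dots,f_k)$ converges almost everywhere.

Moreover, let the $f_j$ be $1$-bounded and $0<\eps\le\frac12$. Then for $x$ outside a set of measure $\eps$, the sequence $A_N(f_1,\dots,f_k)(x)$ has at most $\eps^{-C}$ jumps of size $\eps$. Here $C$ depends only on $R_1,\dots,R_k$.
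\end{theorem}

\noindent Independence is automatic for \eqref{EqRadon}, and it holds in Theorem \ref{ThmKMPWW}. Two examples covered by neither result are
\[
\E_{n\in[N]}\,f_1(S_1^{n}S_2^{n^4}x)f_2(S_3^{n^2}S_4^{n^3}x),\qquad
\E_{n\in[N]^2}\,f_1(S_1^{n_1}S_2^{n_2}S_3^{n_1^2+n_2^2}x)f_2(S_4^{n_1^3+n_2^3}x),
\]
for commuting $S_1,\dots,S_4$. The second corresponds to the pattern in \cite{Zh}.

We now put \eqref{EqAverage} in a normal form. We may assume $R_j(0)=0$ and $R_j\ne0$. In the $\Z$-module generated by the coordinates of $R_j$, the elements of degree at most $d$ form a direct summand for every $d$. Choose a basis $P_j=(P_{j,1},\dots,P_{j,D_j})$ adapted to this filtration. Then $R_j=\sum_iP_{j,i}v_{j,i}$ with $v_{j,i}\in\Z^D$, and the leading forms of $P_{j,1},\dots,P_{j,D_j}$ are linearly independent. Setting $T_j^h:=T^{\sum_ih_iv_{j,i}}$, we get commuting actions $T_j$ of $\Z^{D_j}$ with $T^{R_j(n)}=T_j^{P_j(n)}$. Independence becomes:
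\begin{equation}\label{EqIndep}
\text{the $P_{j,i}$ are nonconstant, and all their leading forms are linearly independent.}
\end{equation}

To allow a modulation we include one more map $P_0:\Z^m\to\Z^{D_0}$, where $D_0=0$ is permitted. Let $d_{j,i}:=\deg P_{j,i}$. Let $\cR_K$ be the set of rational points of a torus whose coordinates have a common denominator at most $K$. The major arcs at scale $N$ are
\[
\fM_j(K):=\big\{\xi\in\T^{D_j}:\text{for some }\theta\in\cR_K,\ |\xi_i-\theta_i|\le KN^{-d_{j,i}}\text{ for all }i\big\}.
\]
Let $\sigma_{j,f}$ be the spectral measure of $f$ for $T_j$, so that $\int e(a\cdot\xi)\,d\sigma_{j,f}=\int T_j^af\cdot\bar f\,d\mu$.

\begin{theorem}[Major arc lemma]\label{ThmMajor}
Let $P_0,\dots,P_k$ satisfy \eqref{EqIndep}. There is $c>0$ such that the following holds. Let $T_1,\dots,T_k$ be commuting actions, $f_0,\dots,f_k$ be $1$-bounded, $\tau:X\to\T^{D_0}$ be measurable, and $1\le K\le N$. Set
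\[
\Lambda:=\int_Xf_0(x)\,\E_{n\in[N]^m}\,e\big(\tau_x\cdot P_0(n)\big)\prod_{j=1}^kf_j(T_j^{P_j(n)}x)\,d\mu(x).
\]
\begin{enumerate}
\item[(i)] If $\tau_x\notin\fM_0(K)$ whenever $f_0(x)\ne0$, then $|\Lambda|\lesssim K^{-c}$.
\item[(ii)] For any $\tau$ and each $1\le j\le k$, we have $|\Lambda|\lesssim K^{-c}+\sigma_{j,f_j}(\fM_j(K))^c$.
\end{enumerate}
\end{theorem}

The main new ingredient needs no independence at all. Given $R(n)=\sum_\alpha c_\alpha n^\alpha$, let $\nu_{R,q,L}$ be the law of $q\sum_{\alpha\ne0}t_\alpha c_\alpha$, where the $t_\alpha$ are independent and uniform in $[L^{|\alpha|}]$. Box norms are defined in Section \ref{SecBox}.

\begin{theorem}\label{ThmBox}
Let $R_1,\dots,R_k:\Z^m\to\Z^D$ be any nonconstant polynomial maps. There are $q,s,C\in\mathbb N_+$ such that the following holds on every system. If $f_0,\dots,f_k$ are $1$-bounded, $0<\delta\le\frac12$, and
\[
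\E_{n\in[\pm N]^m}\Big|\int f_0\prod_{j=1}^kT^{R_j(n)}f_j\Big|\ge\delta,
\]
then for every $1\le L\le\delta^CN$, the box norm of $f_0$ along $s$ copies of each of $\nu_{R_1,q,L},\dots,\nu_{R_k,q,L}$ is at least $\delta^C$.
\end{theorem}

\noindent Besides \cite{KKL} and \cite{HS}, the closest earlier result is due to Koutsogiannis, Kuca and Sun \cite{KKS}. They proved seminorm estimates for the limiting averages in terms of the groups generated by all coefficients, using one seminorm for all the functions. Theorem \ref{ThmBox} holds at each finite scale with polynomial bounds, which is what pointwise convergence requires. Its proof uses the fact that dual functions are closed under products, translations and averaging. This lets us gain one direction of invariance at a time.

\subsection{Pattern finding in the integers}
Theorem \ref{ThmMajor} also gives bounds in the Bergelson--Leibman theorem \cite{BL96}.

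\begin{theorem}\label{ThmPatterns}
For $1\le j\le k$ let $R_j=\sum_{i=1}^{D_j}P_{j,i}v_{j,i}$, where $v_{j,i}\in\Z^D\setminus\{0\}$ and the $P_{j,i}$ are nonconstant, homogeneous and linearly independent. Let $A\subset[N]^D$ have density $\alpha\ge C(\log N)^{-c}$. Then there is $n\in\mathbb N_+^m$ such that $0,R_1(n),\dots,R_k(n)$ are distinct and
\[
\#\{x\in A:x+R_1(n),\dots,x+R_k(n)\in A\}\gtrsim\alpha^{k+1}N^D.
\]
\end{theorem}

\noindent This includes the integer version of the pattern in \cite{Zh}. For earlier bounds on corners, where each $R_j$ moves along one coordinate axis, see \cite{PPS,GMZ}.

\paragraph{Outline of the paper.}
\begin{itemize}
\item Section \ref{SecBox} proves Theorem \ref{ThmBox}, starting from the theorem of \cite{KKL}.
\item Section \ref{SecMajor} deduces Theorem \ref{ThmMajor} by degree-lowering.
\item Section \ref{SecPatterns} proves Theorem \ref{ThmPatterns} by an energy increment.
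\item Section \ref{SecPointwise} proves Theorem \ref{ThmPointwise}.
\item Section \ref{SecRemarks} identifies the limit and explains which cases we do not cover.
\end{itemize}

\paragraph{Notations and conventions.}
\begin{itemize}
\item $[M]:=\Z\cap[1,M]$, $[\pm M]:=\Z\cap[-M,M]$ and $e(t):=e^{2\pi it}$. The symbol $\E$ denotes a normalized average, and $\mathcal C$ denotes complex conjugation.
\item Polynomial maps have integer coefficients. The leading form $R^{\rm top}$ is the homogeneous part of $R$ of highest degree.
\item The constants $c,C>0$ may change from line to line. They and all implied constants depend only on fixed data such as polynomials, frames and Lebesgue exponents. They never depend on the system, the functions or the scales.
\item We always take $0<\delta\le\frac12$. When we choose a parameter to be $\delta^{\pm C}$, the constant $C$ is large in terms of the earlier ones.
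\item \emph{Popularity} is the fact that $0\le Y\le1$ and $\E Y\ge\delta$ imply $\mathbb P(Y\ge\delta/2)\ge\delta/2$.
\item The number of jumps of size $\eps$ of $(a_N)$ is the supremum of the $J$ for which there are $N_0<\dots<N_J$ with $|a_{N_i}-a_{N_{i-1}}|\ge\eps$ for all $i$. The $r$-variation is $V^r(a_N):=\sup_N|a_N|+\sup_{N_0<N_1<\cdots}(\sum_i|a_{N_i}-a_{N_{i-1}}|^r)^{1/r}$.
\end{itemize}

\section{Box Norm Control Along All Coefficients}\label{SecBox}
\subsection{Box norms and frames}
Let $\nu$ be a finitely supported probability measure on $\Z^D$. Write $\nu f:=\E_{a\sim\nu}T^af$, and let $\nu^*$ be the reflection of $\nu$. We say $\nu$ is \emph{$\eps$-invariant} under $a$ if $\|\nu(\cdot-a)-\nu\|_{\ell^1}\le\eps$. Let $\Delta_hf:=f\cdot T^h\bar f$ and $\Delta_{h_1,\dots,h_s}:=\Delta_{h_1}\cdots\Delta_{h_s}$. The box norm along $\nu_1,\dots,\nu_s$ is given by
\[
\|f\|_{\nu_1,\dots,\nu_s}^{2^s}:=\E_{h_i\sim\nu_i*\nu_i^*}\int\Delta_{h_1,\dots,h_s}f .
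\]
We use three standard properties.
\begin{itemize}
\item[(B1)] The box norm is a translation invariant seminorm. It is symmetric in the $\nu_i$, and it does not decrease when a measure is appended. We have $\|f\|_\nu=\|\nu f\|_2$ and
\[
\|f\|_{\nu_1,\dots,\nu_s}^{2^s}=\E_{h_i\sim\nu_i*\nu_i^*,\ i>r}\|\Delta_{h_{r+1},\dots,h_s}f\|_{\nu_1,\dots,\nu_r}^{2^r}.
\]
\item[(B2)] Let $f$ be $1$-bounded, and let $\nu_1$ be $\eps$-invariant under every point in the support of $\nu'$. Then replacing $\nu_1$ by $\nu'$ decreases $\|f\|_{\nu_1,\dots,\nu_s}^{2^s}$ by at most $2\eps$. Indeed, $\|\nu_1g\|_2\le\|\nu_1\nu'g\|_2+\eps\le\|\nu'g\|_2+\eps$ for $1$-bounded $g$.
\item[(B3)] If $b_i(x,t)$ is $1$-bounded and independent of $t_i$, then Cauchy--Schwarz gives
\[
\Big|\E_{t_i\sim\nu_i}\int T^{t_1+\dots+t_s}f\prod_{i=1}^sb_i(\cdot,t)\Big|\le\|f\|_{\nu_1,\dots,\nu_s}.
\]
\end{itemize}

We must keep track of both directions and scales. A \emph{frame} $\cW$ is a finite list of pairs $(w,d)\in\Z^D\times\mathbb N_+$. Let $\cW[M]$ be the law of $\sum_{(w,d)\in\cW}t_{w,d}w$, where the $t_{w,d}$ are independent and uniform in $[M^d]$. Then
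\begin{equation}\label{EqInv}
\cW[M]\text{ is $O(\eps)$-invariant under }\textstyle\sum t_{w,d}w\text{ for all integers }|t_{w,d}|\le\eps M^d.
\end{equation}
Let $q\cW$ be the frame obtained by multiplying all vectors by $q$. Let $\langle\cW\rangle_d$ be the rational span of the vectors $w$ with $(w,d')\in\cW$ and $d'\ge d$.

Write $\cV\preceq\cW$ if $v\in\langle\cW\rangle_d$ for every $(v,d)\in\cV$. This relation is transitive. If $\cV\preceq\cW$, then by clearing denominators and using \eqref{EqInv} we find $q$ such that
\begin{equation}\label{EqInv2}
\cW[M]\text{ is $O(L/M)$-invariant under the support of }q\cV[L],\qquad1\le L\le M.
\end{equation}
The same holds for any fixed multiple of $q$. The frame of $R=\sum c_\alpha n^\alpha$ is $\cV(R):=((c_\alpha,|\alpha|))_{\alpha\ne0}$. Thus $\nu_{R,q,L}=q\cV(R)[L]$.

\subsection{Control by leading forms}
We quote the following special case of \cite[Theorem 1.6]{KKL}. Its box norm is taken with respect to counting measure on $\Z^D$.

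\begin{theorem}[Kravitz--Kuca--Leng]\label{ThmKKL}
Let $U_1,\dots,U_l:\Z\to\Z^D$ be distinct nonzero polynomials vanishing at $0$, with degrees $d_i$ and leading coefficients $\beta_i$. There are $s,C$ such that the following holds. Let $H\ge\delta^{-C}$ and $B\ge CH^{\max d_i}$ be integers, and let $g_0,\dots,g_l$ be $1$-bounded and supported in $[B]^D$. If
\[
\Big|\sum_{a\in\Z^D}\E_{t\in[H]}\,g_0(a)\prod_ig_i(a+U_i(t))\Big|\ge\delta B^D,
\]
then $\|g_0\|^{2^{ls}}\ge\delta^CB^D$, where the box norm is along $s$ copies of the uniform measure on each $\beta_i\cdot[\pm H^{d_i}]$.
\end{theorem}

\begin{lemma}\label{LemLeading}
Let $U_1,\dots,U_l:\Z^m\to\Z^D$ be polynomial maps of degrees $d_i\ge1$, and fix $z\in\Z^m$. Suppose that $N\ge\delta^{-C}$, that $f$ and the $g_i$ are $1$-bounded, and that
\begin{equation}\label{EqCorr}
\E_{n\in[\pm N]^m}\Big|\int f\prod_{i=1}^lT^{U_i(n)}g_i\Big|\ge\delta .
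\end{equation}
Then for some $M\in[\delta^{O(1)}N,N]$, the box norm of $f$ along a fixed number of copies of each $(U_i^{\rm top}(z),d_i)[M]$ is at least $\delta^{O(1)}$.
\end{lemma}

\begin{proof}
Let $H:=\lfloor c\delta N\rfloor$. Shifting $n$ by $tz$ with $t\in[H]$ changes \eqref{EqCorr} by at most $\delta/2$. Average over $t$ and fix $n$ by pigeonholing. Write $U_i(n+tz)=\sum_rt^r\beta_{i,r}$, so that $\beta_{i,d_i}=U_i^{\rm top}(z)$, and absorb $\beta_{i,0}$ into $g_i$.

Let a lattice with basis $(\mathbf e_{i,r})_{i\le l,\,1\le r\le d_i}$ act on $X$, with $\mathbf e_{i,r}$ acting as $T^{\beta_{i,r}}$. Our pattern is now given by the polynomials $\sum_{r\ge1}t^r\mathbf e_{i,r}$, which do not depend on $n$. By Cauchy--Schwarz, the corresponding average on $X\times X$ for the functions $f\otimes\bar f$ and $g_i\otimes\bar g_i$ is at least $\delta^2/4$, with no absolute values inside.

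Restrict these functions to the part of an orbit indexed by a cube of side $B$. For large $B$, popularity shows that Theorem \ref{ThmKKL} applies on a set of orbits of measure $\delta^{O(1)}$. Integrate its conclusion, using that box norms are nonnegative on the other orbits, and let $B\to\infty$. We get $\E_h|\int\Delta_hf|^2\ge\delta^{O(1)}$, where $h$ is distributed as in the box norm along the progressions $U_i^{\rm top}(z)\cdot[\pm H^{d_i}]$. Since $|\int g|\le\|\nu g\|_2$ for every $\nu$, the claim follows from (B1) and (B2) with $M=\delta^CN$.
\end{proof}

\subsection{Removing the other functions}
The next lemma is a form of Bergelson's PET induction \cite{Ber}. Its point is that the lower order coefficients survive.

\begin{lemma}\label{LemRemove}
Let $U_1,\dots,U_l:\Z^m\to\Z^D$ be nonconstant and of degree at most $d_0$. There are $r\ge1$ and polynomial maps $S_\omega:\Z^{m(r+1)}\to\Z^D$, $\omega\in\{0,1\}^r$, of degree at most $d_0$ with the following properties.
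\begin{enumerate}
\item For $\omega\ne\omega'$ there is $i$ such that $\cV(U_i)\preceq\cV(S_\omega-S_{\omega'})$.
\item For $1$-bounded functions, \eqref{EqCorr} implies
\[
\E_{y\in[\pm2N]^{m(r+1)}}\Big|\int\prod_\omega T^{S_\omega(y)}\mathcal C^{|\omega|}f\Big|\ge\delta^{O(1)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
After $t$ steps we will have a lower bound $\delta^{O(1)}$ for
\[
I_t:=\E_{h\in[\pm2N]^{mt}}\E_{n\in[\pm N]^m}\Big|\int\prod_{\omega\in\{0,1\}^t}T^{S_\omega(n,h)}\mathcal C^{|\omega|}f\prod_{U\in\cU}T^{U(n,h)}g_{U,h}\Big|.
\]
Here the $g_{U,h}$ are $1$-bounded, and $\cU$ is a finite list of polynomial maps of positive degree in $n$. Initially $S_\emptyset=0$ and $\cU=(U_i)$.

If $\cU$ is nonempty, choose $U_*\in\cU$ of least degree in $n$, and compose the integrand with $T^{-U_*(n,h)}$. The factors for which $U-U_*$ is independent of $n$ can now be taken outside $\E_n$. Write the absolute value as a phase depending on $(n,h)$, and remove these factors by Cauchy--Schwarz. This gives $I_t^2\lesssim I_{t+1}$, where the new maps are
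\[
(S_\omega-U_*)(n+\iota h_{t+1},h),\qquad(U-U_*)(n+\iota h_{t+1},h),\qquad\iota\in\{0,1\},
\]
and $U$ runs over the members not removed. Total degrees stay at most $d_0$.

Let $w_d$ be the number of distinct leading forms in $n$ of degree $d$ in $\cU$, with coefficients viewed as polynomials in $h$. A step lowers $w_d$ by one for $d=\deg_nU_*$, and leaves $w_d$ unchanged for larger $d$. So $(w_{d_0},\dots,w_1)$ decreases lexicographically, and $\cU$ becomes empty after finitely many steps. This proves the second property.

At every stage, when $h=0$ all the $S_\omega$ coincide, and each $U-S_\omega$ equals some $U_i(n)$. Suppose $\omega_t\ne\omega'_t$, and set $h_{t'}=0$ for all $t'\ne t$. The steps after the $t$-th subtract the same map from all the $S_\omega$. Hence at the end
\[
S_\omega-S_{\omega'}=\pm\big(U_i(n+h_t)-U_i(n)\big)
\]
for some $i$. Now set $n=0$. For $\alpha\ne0$, the coefficient of $h_t^\alpha$ in $S_\omega-S_{\omega'}$ is, up to sign, the coefficient of $n^\alpha$ in $U_i$. This proves the first property.
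\end{proof}

\subsection{Dual functions are structured}
Fix $R_1,\dots,R_k$ as in Theorem \ref{ThmBox}, and let $d_0$ be their largest degree. Write $\|f\|_{q,s,L}$ for the box norm in that theorem. Given $\delta$ and $N$, we call $f$ \emph{structured} if
\[
\|f\|_{q,s,L}\ge\delta^C,\qquad\forall\,1\le L\le\delta^CN,
\]
with $q,s,C$ depending only on the fixed data. This is vacuous if $N<\delta^{-C}$, so we may always assume that $N$ exceeds a large power of $1/\delta$. By (B1) and (B2), we may enlarge $s$ and replace $q$ by a multiple, provided we enlarge $C$.

A polynomial map $U$, in any number of variables, is \emph{admissible} if $\deg U\le d_0$ and $\cV(R_j)\preceq\cV(U)$ for some $j$. For a nonempty finite list $\cU$ of admissible maps on $\Z^{m'}$, let $\mathcal D(\cU)$ be the convex hull of the dual functions
\[
\E_{n\in[\pm N]^{m'}}\,w(n)\prod_{U\in\cU}T^{U(n)}g_U,\qquad|w|,|g_U|\le1.
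\]
This class is closed under translation and conjugation. A product of $b$ of its members lies in $\mathcal D(\cU')$, where $\cU'$ consists of $b$ copies of $\cU$ in disjoint sets of variables. The members of $\cU'$ are again admissible.

\begin{proposition}\label{PropDual}
Fix a list $\cU$ as above and a frame $\cH$ with degrees at most $d_0$. If $F\in\mathcal D(\cU)$ and $\|\cH[M]F\|_2\ge\delta$ for some $M\in[\delta N,N]$, then $F$ is structured.
\end{proposition}

\noindent We will apply this with $\cH$ empty, when $\cH[M]F=F$. Improving a box norm one direction at a time is in the spirit of the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}.

\begin{proof}
We use downward induction on $\sum_{d\le d_0}\dim\langle\cH\rangle_d\le d_0D$, for all lists $\cU$ at once. Let $u:=\cH[M]F\in\mathcal D(\cU)$. By the triangle inequality it suffices to show that $u$ is structured.

Suppose $\cV(R_j)\preceq\cH$ for some $j$. Then \eqref{EqInv2} gives $\|\nu_{R_j,q,L}u\|_2\ge\delta/2$ for $L\le\delta^CN$, and (B1) finishes the proof. This covers the base of the induction. Assume from now on that there is no such $j$.

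\emph{Step 1: finding new directions.} Expand one copy of $u$ in $\int\bar uu\ge\delta^2$. We get \eqref{EqCorr} for $\bar u$ and the list $\cU$, with $\delta^2$ in place of $\delta$. Apply Lemma \ref{LemRemove} and translate by $-S_0$. We obtain admissible maps $S_1,\dots,S_l$ on some $\Z^{m''}$ such that
\begin{equation}\label{EqAllu}
\E_{y\in[\pm2N]^{m''}}\Big|\int u\prod_{i=1}^lT^{S_i(y)}u_i\Big|\ge\delta^{O(1)},\qquad u_i\in\{u,\bar u\}.
\end{equation}
Now every function in the average is almost invariant along $\cH$.

Write $S_i=S_i'+S_i''$, where $S_i''$ collects the nonconstant terms $c_\alpha y^\alpha$ with $c_\alpha\in\langle\cH\rangle_{|\alpha|}$. If $S_i'$ were constant, we would have $\cV(R_j)\preceq\cV(S_i)\preceq\cH$ for some $j$. Hence $d_i:=\deg S_i'\ge1$, and the leading form of $S_i'$ is nonzero modulo $\langle\cH\rangle_{d_i}$. So we can fix $z\in\Z^{m''}$ such that
\[
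v_i:=(S_i')^{\rm top}(z)\notin\langle\cH\rangle_{d_i},\qquad\forall\,i.
\]

Partition $[\pm2N]^{m''}$ into $O(\eps^{-m''})$ cells of diameter at most $\eps N$. We take each cell inside one residue class modulo a fixed integer which clears the denominators in the relations $\cV(S_i'')\preceq\cH$. If $y,y_0$ lie in one cell, then \eqref{EqInv} gives
\[
\|T^{S_i''(y)}u-T^{S_i''(y_0)}u\|_\infty\lesssim\eps\delta^{-d_0}.
\]
Take $\eps=\delta^C$ and make this replacement in \eqref{EqAllu}. Pigeonhole a cell, and then extend the average to all $y$ by positivity. This gives \eqref{EqAllu} with $S_i'$ in place of $S_i$ and $T^{S_i''(y_0)}u_i$ in place of $u_i$. By Lemma \ref{LemLeading}, after relabelling the pairs $(v_i,d_i)$ to allow repetitions,
\begin{equation}\label{EqNewDir}
\|u\|_{\nu_1,\dots,\nu_b}\ge\delta^{O(1)},\qquad\nu_i=(v_i,d_i)[M_1],\quad M_1\ge\delta^{O(1)}N.
\end{equation}

\emph{Step 2: replacing the new directions.} By (B1) and popularity, we have $\|\nu_1\Delta_hu\|_2\ge\delta^{O(1)}$ for a set of $h=(h_2,\dots,h_b)$ of probability at least $\delta^{O(1)}$.

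Let $\cH'$ be $\cH$ with $(v_1,d_1)$ appended, and let $M_2=\delta^CN$. The function $\Delta_hu$ is a product of translates of $u$ and $\bar u$. Hence $\|\cH[M_2]\Delta_hu-\Delta_hu\|_\infty\lesssim M_2/M$. Together with (B2), this shows that for the above $h$,
\[
\|\cH'[M_2]\Delta_hu\|_2\ge\delta^{O(1)}.
\]
For the same reason $\Delta_hu\in\mathcal D(\cU')$, where $\cU'$ does not depend on $h$. Since $v_1\notin\langle\cH\rangle_{d_1}$, the induction hypothesis applies to $\cH'$. It gives $\|\Delta_hu\|_{q_1,s_1,L_1}\ge\delta^{O(1)}$, where $q_1$, $s_1$ and $L_1=\delta^{O(1)}N$ do not depend on $h$. Average over $h$ and use (B1). We see that \eqref{EqNewDir} remains true when $\nu_1$ is replaced by the measures defining $\|\cdot\|_{q_1,s_1,L_1}$.

This step used nothing about the other measures in the list, and left them unchanged. So we may repeat it for $\nu_2,\dots,\nu_b$. Finally, (B2) lets us pass to a common $q$ and to any $L\le\delta^CN$. Thus $u$ is structured.
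\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmBox}]
We replace functions by dual functions one at a time, as in \cite{PP}. Lemma \ref{LemRemove} gives
\begin{equation}\label{EqStash}
\E_y\Big|\int\prod_\omega T^{S_\omega(y)}\phi_\omega\Big|\ge\delta^{O(1)}
\end{equation}
with $\phi_\omega=\mathcal C^{|\omega|}f_0$. Every difference $S_{\omega'}-S_\omega$ with $\omega'\ne\omega$ is admissible.

Fix $\omega\ne0$. The left side of \eqref{EqStash} equals $\int\phi_\omega F_\omega$, where $F_\omega$ is a dual function at scale $2N$ for the list $(S_{\omega'}-S_\omega)_{\omega'\ne\omega}$. So $\|F_\omega\|_2\ge\delta^{O(1)}$. Proposition \ref{PropDual} gives $\|F_\omega\|_{q,s,L_\omega}\ge\delta^{O(1)}$ with $L_\omega=\delta^{O(1)}N$. Expanding this norm, we see that \eqref{EqStash} persists when $\phi_\omega$ is replaced by
\[
\E_{h^\omega}\prod_{\iota\in\{0,1\}^{ks}\setminus\{0\}}T^{\iota\cdot h^\omega}\mathcal C^{|\iota|}F_\omega .
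\]
Do this for each $\omega\ne0$ in turn, with common $q$ and $s$. Then fix $y$ by pigeonholing, and absorb the translations into the $F_\omega$. We get
\[
\Big|\E_{(h^\omega)}\int f_0\prod_{\omega\ne0}\prod_{\iota\ne0}T^{\iota\cdot h^\omega}\mathcal C^{|\iota|}F_\omega\Big|\ge\delta^{O(1)}.
\]
Let $1\le L\le\delta^CN$, and draw $t_1,\dots,t_{ks}$ from the measures defining $\|\cdot\|_{q,s,L}$. Compose the integrand with $T^{\sum t_i}$, and shift each $h_i^\omega$ to $h_i^\omega-t_i$. By \eqref{EqInv} the error is $O(L/\min L_\omega)$. The factor indexed by $(\omega,\iota)$ is now independent of $t_i$ whenever $\iota_i=1$. So (B3) gives $\|f_0\|_{q,s,L}\ge\delta^{O(1)}$.
\end{proof}

\section{Major Arc Lemmas Along Polynomial Maps}\label{SecMajor}
We prove Theorem \ref{ThmMajor} by induction on $k$, for all $P_0$ at once. Given Theorem \ref{ThmBox}, the argument follows the degree-lowering scheme of \cite{PP,PPS,KMPWW,Zh}.

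\subsection{The base case}
Suppose that the coordinates $P_i$ of a map $P$ have degrees $d_i\ge1$ and linearly independent leading forms. If $\xi$ annihilates $\langle\cV(P)\rangle_d$, then $\deg(\xi\cdot P)<d$, so $\xi_i=0$ whenever $d_i\ge d$. By duality, the standard basis vectors satisfy
\begin{equation}\label{EqBasis}
\big((\mathbf e_i,d_i)\big)_i\preceq\cV(P).
\end{equation}
We use Weyl's inequality in the following form \cite[Theorem 8.6 and erratum]{GT}. If $N\ge\delta^{-C}$ and $|\E_{n\in[N]^m}e(\sum_{|\alpha|\le d}\beta_\alpha n^\alpha)|\ge\delta$, then there is $1\le q\le\delta^{-O(1)}$ with $\|q\beta_\alpha\|_{\T}\le\delta^{-O(1)}N^{-|\alpha|}$ for all $\alpha\ne0$. Combining this with \eqref{EqBasis}, we get for $K\le N$
\begin{equation}\label{EqWeyl}
\big|\E_{n\in[N]^m}e(\xi\cdot P(n))\big|\lesssim K^{-c}\quad\text{for $\xi$ outside the major arcs $\fM(K)$ of $P$}.
\end{equation}
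This is the case $k=0$. From now on let $k\ge1$ and $|\Lambda|\ge\delta$. Since $K\le N$, we may assume $N\ge\delta^{-C}$.

\subsection{Gowers norm control of the dual function}
Let $G:=\prod_i\Z/H_i\Z$ with $H_i:=\lceil\delta^{-C}N^{d_{k,i}}\rceil$, and identify it with $\prod_i[0,H_i)$. We make $X\times G$ a system by letting $T_k$ translate $G$, and letting $T_j$ act on $X$ for $j<k$. Put $\tilde f_j(x,z):=f_j(T_k^zx)$ and $\tilde\tau_{x,z}:=\tau_{T_k^zx}$. Define
\[
\Psi_n(x,z):=\tilde f_0(x,z)\,e\big(\tilde\tau_{x,z}\cdot P_0(n)\big)\prod_{1\le j<k}\tilde f_j(T_j^{P_j(n)}x,z),\qquad
F(x,z):=\E_{n\in[N]^m}\Psi_n(x,z-P_k(n)).
\]
The quantity $\int\tilde f_kF$ differs from $\Lambda$ only through the $z$ for which $z+P_k(n)$ wraps around. These contribute at most $\delta/2$, so $\|F\|_2\ge\delta/2$.

To apply Theorem \ref{ThmBox}, we realize the phase by a further action. Let $S$ be the joint action of $T_1,\dots,T_k$ on $X\times G$, indexed by $\Gamma:=\Z^{D_1+\dots+D_k}$. On $(X\times G)\times\T^\Gamma$ define
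\[
S^a(w,y):=\big(S^aw,(y_{b+a})_b\big),\qquad T_0^h(w,y):=\big(w,(y_b+\tilde\tau_{S^bw}\cdot h)_b\big).
\]
These actions commute and preserve the product measure. The function $g(w,y):=e(y_0)$ satisfies $e(\tilde\tau\cdot h)=\bar g\cdot T_0^hg$.

View each $P_j$ as a map into $\bigoplus_{j=0}^k\Z^{D_j}$. Then $\int\bar FF$ is an average as in Theorem \ref{ThmBox}, with $\bar F$ in the role of $f_0$. Its maps are $-P_k$ and $P_j-P_k$ for $0\le j<k$. By \eqref{EqBasis}, the frame of each of them dominates $\mathcal E:=((\mathbf e_{k,i},d_{k,i}))_i$. Theorem \ref{ThmBox}, \eqref{EqInv2} and (B2) show that the box norm of $F$ along $s-1$ copies of $\nu:=q\mathcal E[L]$ is at least $\delta^{O(1)}$. Here $q$ and $s\ge2$ are fixed, and $L=\delta^{O(1)}N$.

The image of $\nu$ in $G$ has density at most $\delta^{-O(1)}$. Writing $F_x:=F(x,\cdot)$, we deduce $\int\E_{h\in G^{s-1}}|\E_z\Delta_hF_x(z)|\,d\mu\ge\delta^{O(1)}$. By Cauchy--Schwarz,
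\begin{equation}\label{EqUs}
\int_X\|F_x\|_{U^s(G)}^{2^s}\,d\mu(x)\ge\delta^{O(1)},
\end{equation}
where $U^s(G)$ is the box norm along $s$ copies of the uniform measure on $G$.

\subsection{Degree-lowering}
Suppose \eqref{EqUs} holds with $s=r+2\ge3$. We show that it holds with $s-1$. Regard $\widehat G$ as a subset of $\T^{D_k}$. By popularity and the bound $\|f\|_{U^2}^4\le\|\hat f\|_\infty^2$ for $1$-bounded $f$, there are a measurable map $\phi:X\times G^r\to\widehat G$ and a set $\Upsilon\subset X\times G^r$ of measure at least $\delta^{O(1)}$ such that
\begin{equation}\label{EqBigCoeff}
\big|\E_z\Delta_hF_x(z)\,e(\phi_x(h)\cdot z)\big|\ge\delta^{O(1)},\qquad\forall\,(x,h)\in\Upsilon.
\end{equation}

We now perform the dual--difference interchange \cite[Lemma 6.3]{PP}. Average \eqref{EqBigCoeff} over $\Upsilon$, writing the absolute value as a phase. Expand the definition of $F$ in the single factor evaluated at $z+h_1+\dots+h_r$. Every other copy of $F$ is independent of some $h_i$, and is removed by Cauchy--Schwarz in $h_1,\dots,h_r$. After shifting $z$ we obtain
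\begin{equation}\label{EqInterchange}
\int_X\E_{h^0,h^1\in G^r}1_\Upsilon(x,h^0)\,\E_z\Big|\E_n\Delta_{h^0-h^1}\Psi_n(x,z)\,e\big(\Phi_x(h^0,h^1)\cdot P_k(n)\big)\Big|\,d\mu\ge\delta^{O(1)}.
\end{equation}
Here the derivatives act on $z$, and $\Phi_x(h^0,h^1):=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}\phi_x(h_1^{\omega_1},\dots,h_r^{\omega_r})$.

For fixed $h^0,h^1,z$, the integral over $X$ in \eqref{EqInterchange} is a form as in Theorem \ref{ThmMajor}. It has the actions $T_1,\dots,T_{k-1}$, and the map $(P_0,P_k)$ in place of $P_0$. By part (i) of the induction hypothesis, the $x$ with $\Phi_x(h^0,h^1)\notin\fM_k(K_1)$ contribute $O(K_1^{-c})$. This is negligible for $K_1=\delta^{-C}$.

The set $\widehat G\cap\fM_k(K_1)$ has at most $\delta^{-O(1)}$ elements. So we can fix $h^1$ and $\xi\in\widehat G$ such that $\Phi_x(h,h^1)=\xi$ for all $(x,h)$ in a subset of $\Upsilon$ of measure at least $\delta^{O(1)}$. On this subset, $\phi_x(h)$ agrees with a sum $\psi_x(h)$ of $\widehat G$-valued functions, each independent of some $h_i$. By \eqref{EqBigCoeff} and positivity,
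\[
\delta^{O(1)}\le\int\E_h\big|\E_z\Delta_hF_x(z)\,e(\psi_x(h)\cdot z)\big|^2d\mu=\int\E_{a\in G}\E_{h,z}\Delta_h\Delta_aF_x(z)\,e(-\psi_x(h)\cdot a)\,d\mu.
\]
By (B3), the right side is at most $\int\E_a\|\Delta_aF_x\|_{U^r}\,d\mu\le\int\|F_x\|_{U^{r+1}}^2\,d\mu$. This gives \eqref{EqUs} with $s-1$.

\subsection{Passing to a shorter average}
Iterating, we reach \eqref{EqUs} with $s=2$. So $\int|\E_zF_x(z)e(\phi_x\cdot z)|\,d\mu\ge\delta^{O(1)}$ for some measurable $\phi:X\to\widehat G$. Expand $F$, shift $z$ by $P_k(n)$, and fix $z$ by pigeonholing. Composing with $T_k^{-z}$ on $X$, we find a measurable $\phi'$ with
\[
\int|f_0|\,\Big|\E_{n\in[N]^m}e\big(\tau_x\cdot P_0(n)+\phi'_x\cdot P_k(n)\big)\prod_{1\le j<k}T_j^{P_j(n)}f_j\Big|\,d\mu\ge\delta^{O(1)}.
\]
The induction hypothesis now gives (i), and it gives (ii) for $j<k$. If $k\ge2$, the case $j=k$ follows by relabelling.

It remains to prove (ii) for $k=1$. By (i), we may discard the $x$ with $\tau_x\notin\fM_0(\delta^{-C})$ at a cost of $\delta/2$. Cover these major arcs by $\delta^{-O(1)}$ boxes with sides $c\delta N^{-d_{0,i}}$. Replacing $\tau_x$ by the centre of its box costs at most $\delta/4$. By pigeonholing, there is a constant $\tau$ such that
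\[
\delta^{O(1)}\le\big\|\E_ne(\tau\cdot P_0(n))T_1^{P_1(n)}f_1\big\|_2^2\lesssim K^{-c}+\sigma_{1,f_1}(\fM_1(K)).
\]
The last step uses the spectral theorem and \eqref{EqWeyl} for $(P_0,P_1)$. This proves Theorem \ref{ThmMajor}.\qed

\medskip
We will also need a version for unbounded functions.

\begin{corollary}\label{CorLp}
Assume \eqref{EqIndep}. There are $c>0$ and an even integer $p>2k$ such that, if $\|f_i\|_p\le1$ for all $i$ and $K\le N$, then for each $j$,
\[
\|A_N(f_1,\dots,f_k)\|_1\lesssim K^{-c}+\sigma_{j,f_j}(\fM_j(K))^c.
\]
\end{corollary}

\begin{proof}
Let $\kappa:=K^{-1}+\sigma_{j,f_j}(\fM_j(K))^{1/2}$. We may assume $\kappa\le1$. Define $H$ by $H^{1-p/2k}=\kappa$, and let $f_i':=f_i1_{|f_i|\le H}$. Then $\|f_i-f_i'\|_{2k}\le\kappa$, so $\sigma_{j,f_j'}(\fM_j(K))\le4\kappa^2$. H\"older's inequality and Theorem \ref{ThmMajor} give $\|A_N(f_1,\dots,f_k)\|_1\lesssim\kappa+H^k\kappa^{c}$, with $c$ independent of $p$. For large $p$ we have $H^k\le\kappa^{-c/2}$.
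\end{proof}

\section{Finding Patterns in the Integers}\label{SecPatterns}
We prove Theorem \ref{ThmPatterns} by an energy increment, in the spirit of \cite{PPS}. Let $X:=(\Z/3N\Z)^D$, and let $T_j^h$ be translation by $\sum_ih_iv_{j,i}$. Put $f:=1_A$ and $\beta:=\mu(A)=3^{-D}\alpha$. Define $\eps$ by $3\eps=\frac\beta2(\frac\beta{2k})^k$, and let $K=\eps^{-C}$. For $q\in\mathbb N_+$ and $M\ge1$ set
\[
\Omega_j(q,M):=\{\xi:\|q^{d_{j,i}}\xi_i\|_\T\le M^{-d_{j,i}}\ \forall i\},\qquad\mathcal E(q,M):=\sum_j\sigma_{j,f}(\Omega_j(q,M))\le k.
\]

\begin{lemma}\label{LemIncrement}
Let $M\ge K^3$ and $N':=\lfloor M/K^2\rfloor$. Then either
\begin{equation}\label{EqCount}
\E_{n\in[N']^m}\int f\prod_jT_j^{P_j(qn)}f\ge\eps,
\end{equation}
or $\mathcal E(qq',M/K^3)\ge\mathcal E(q,M)+\eps^{O(1)}$ for some $q'\le K$.
\end{lemma}

\begin{proof}
Let $\nu_j$ be the uniform measure on $\prod_iq^{d_{j,i}}\cdot[(M/K)^{d_{j,i}}]$, acting through $T_j$. Put $u_j:=\nu_j\nu_j^*f$ and $B_j:=\{x\in A:u_j(x)<\beta/2k\}$. Then
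\[
\mu(B_j)^2\le\|\nu_j^*1_{B_j}\|_2^2\le\int1_{B_j}u_j\le\frac\beta{2k}\mu(B_j).
\]
So $\mu(B_j)\le\beta/2k$, and hence $\int f\prod_ju_j\ge3\eps$. By homogeneity, $T_j^{P_j(qn)}u_j=u_j+O(1/K)$ for $n\in[N']^m$. Therefore $\E_n\int f\prod_jT_j^{P_j(qn)}u_j\ge2\eps$.

Suppose \eqref{EqCount} fails. By telescoping, for some $j$ there is a form with $f-u_j$ in the $j$-th place and of size at least $\eps/k$. By homogeneity, this is a form for the fixed maps $P_1,\dots,P_k$ and the actions $h\mapsto T_j^{(q^{d_{j,i}}h_i)_i}$. Apply Theorem \ref{ThmMajor}(ii) and pigeonhole the denominator. We find $q'\le\eps^{-O(1)}$ such that $\sigma_{j,f-u_j}$ gives mass at least $\eps^{O(1)}$ to the set
\[
\{\xi:\|q'q^{d_{j,i}}\xi_i\|_\T\le\eps^{-O(1)}(N')^{-d_{j,i}}\ \forall i\}.
\]
These exponents do not depend on the choice of $K$. So for $K$ large the set lies in $\Omega_j(qq',M/K^3)$.

We have $d\sigma_{j,f-u_j}=(1-|\hat\nu_j|^2)^2\,d\sigma_{j,f}$. This density is at most $1$, and it is $O(K^{-2})$ on $\Omega_j(q,M)$. Also $\Omega_i(q,M)\subset\Omega_i(qq',M/K^3)$ for every $i$. The increment follows.
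\end{proof}

Start from $q=1$ and $M=M_0:=cN^{1/d}$, where $d$ is the largest degree. At most $\eps^{-O(1)}$ increments can occur. The assumption on $\alpha$ ensures that $M\ge K^3$ throughout, so we reach \eqref{EqCount}. At that point $qN'\le M_0$. Hence $|R_j(qn)|_\infty\le N$, and no configuration wraps around.

The proportion of $n\in[N']^m$ for which two of $0,R_1(qn),\dots,R_k(qn)$ coincide is $O(1/N')$, which is at most $\eps/2$. Pigeonholing among the other $n$ proves Theorem \ref{ThmPatterns}.\qed

\section{Pointwise Convergence}\label{SecPointwise}
We prove Theorem \ref{ThmPointwise} in the normal form \eqref{EqIndep}. By H\"older's inequality and the maximal inequality for \eqref{EqRadon} \cite{MT}, the operator $\sup_N|A_N|$ is bounded on $\prod_jL^{p_j}$ when $\sum_j1/p_j<1$. By density, it suffices to prove the jump bound. So let $f_1,\dots,f_k$ be $1$-bounded.

The overall scheme is that of \cite{KMT,KMPWW}. We decompose by Ionescu--Wainger multipliers, and treat the widths of the arcs separately from their denominators. For the widths we use a refinement argument in the style of Christ \cite{Chr}. For the denominators we use stopping times, as in Bourgain's entropy argument \cite{Bou}.

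\subsection{Reduction to two maximal estimates}
A function $\fm$ on $\T^{D_j}$ defines an operator $\fm(T_j)$ through the spectral theorem. Our multipliers are smooth, so these operators are absolutely convergent combinations of the $T_j^a$. Estimates on $\ell^p(\Z^{D_j})$ pass to $X$ by Calder\'on transference.

On $\mathbb R^{D_j}$ let $|\xi|_*:=\max_i|\xi_i|^{1/d_{j,i}}$. Fix a smooth $0\le\eta\le1$ which equals $1$ on $[-1,1]^{D_j}$ and is supported in $[-2,2]^{D_j}$. Put $\eta_M(\xi):=\eta((M^{d_{j,i}}\xi_i)_i)$. We use two known results.
\begin{itemize}
\item[(IW)] Let $p$ be even, $\rho>0$ and $K\ge10$. If $\fm$ is supported in $\{|\xi|_\infty\le(4pK^p)^{-1}\}$, then the $\ell^p$ multiplier norm of $\sum_{\theta\in\cR_K}\fm(\cdot-\theta)$ is at most $C_{p,\rho}K^\rho$ times the $L^p(\mathbb R^{D_j})$ multiplier norm of $\fm$. This is \cite[Theorem 1.9]{KMSZ}, which builds on \cite{IW,KMPWW}.
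\item[(V)] Let $r>2$, $1<p<\infty$ and $Q\in\mathbb N_+$. The multipliers $\sum_{\theta\in(Q^{-1}\Z/\Z)^{D_j}}\eta_M(\cdot-\theta)$, $M\ge10Q$, satisfy an $r$-variation inequality on $\ell^p$, uniformly in $Q$. This is the variation inequality for approximate identities \cite{JSW} combined with the sampling principle \cite[Corollary 2.1]{MSW}. By modulation, the case $Q=1$ holds around any single frequency.
\end{itemize}

Let $\D\subset\mathbb N_+$ be any set whose consecutive elements have ratio at least $2$. All estimates will be uniform in $\D$. Let $K$ be a sufficiently large power of $2$, and put $\D_K:=\{N\in\D:N\ge K^{\log K}\}$. Thus $N\in\D_K$ exceeds every fixed power of $K$ that appears below.

For $\theta\in\T^{D_j}$, $t\in[0,1]^m$ and $K\le L\le K^{O(1)}$, define
\[
f_j^\theta[M]:=\eta_M(\cdot-\theta)(T_j)f_j,\qquad\fm_{N,t}(\xi):=\eta_{N/L}(\xi)\,e(\xi\cdot P_j(Nt)),\qquad F_{j,N,t}^\theta:=\fm_{N,t}(\cdot-\theta)(T_j)f_j.
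\]
The kernels are modulated Schwartz bumps, so these functions are $O(1)$. For the same reason,
\begin{equation}\label{EqBernstein}
\big\|T_j^af_j^\theta[M]-e(a\cdot\theta)f_j^\theta[M]\big\|_\infty\lesssim\max_i|a_i|M^{-d_{j,i}},
\end{equation}
and $F_{j,N,t}^\theta$ obeys the same bound with $M=N/L$. It is also $L^{O(1)}$-Lipschitz in $t$. Moreover,
\begin{equation}\label{EqSymbol}
|\fm_{N,t}-\eta_{N/L}|(\xi)\lesssim\min(1,N|\xi|_*)\,1_{N|\xi|_*\le2L},
\end{equation}
and the sum of the right side over $N\in\D$ is $O(\log L)$. Hence
\begin{equation}\label{EqSquare}
\sum_{N\in\D_K}\big\|F_{j,N,t}^\theta-f_j^\theta[N/L]\big\|_2^2\lesssim\log L .
\end{equation}

For a tuple $\theta=(\theta_1,\dots,\theta_k)$, write $\theta\in\cR_K^k$ if each $\theta_j\in\cR_K$. Let $\mathfrak S(\theta)$ be the mean of the periodic function $e(\sum_j\theta_j\cdot P_j(n))$. Define
\[
B_N(K,L):=\sum_{\theta\in\cR_K^k}A_N\big(f_1^{\theta_1}[N/L],\dots,f_k^{\theta_k}[N/L]\big).
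\]
We have $T_j^{P_j(n)}f_j^{\theta_j}[N/L]=e(\theta_j\cdot P_j(n))F_{j,N,n/N}^{\theta_j}$. Splitting $n$ into residue classes and comparing sums with integrals, we get the pointwise formula
\begin{equation}\label{EqModel}
B_N(K,L)=\sum_{\theta\in\cR_K^k}\mathfrak S(\theta)\int_{[0,1]^m}\prod_jF_{j,N,t}^{\theta_j}\,dt+O\big(K^{O(1)}/N\big).
\end{equation}

\begin{proposition}\label{PropWidth}
There is $c>0$, depending only on the $P_j$, such that for large $L$, $L\le L'\le L^2$ and $\theta\in\cR_L^k$,
\[
\Big\|\sup_{N\in\D,\,N\ge L^{10}}\big|A_N\big((f_j^{\theta_j}[N/L'])_j\big)-A_N\big((f_j^{\theta_j}[N/L])_j\big)\big|\Big\|_1\lesssim L^{-c}.
\]
\end{proposition}

\begin{proposition}\label{PropHeight}
If $K\le L\le K^{O(1)}$, then
\[
\Big\|\sup_{N\in\D_K}|B_N(2K,L)-B_N(K,L)|\Big\|_1\lesssim K^{-c}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThmPointwise}]
Let $B_N(K):=B_N(K,K^{C_1})$. Choose $C_1$ so large that the gain in Proposition \ref{PropWidth} beats $\#\cR_K^k$ by a factor $K$. Then the two propositions give
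\[
\Big\|\sup_{N\in\D_K}|B_N(2K)-B_N(K)|\Big\|_1\lesssim K^{-c}.
\]
For $N\in\D_K$ let $g_j:=\sum_{\theta\in\cR_K}f_j^\theta[N/K^{C_1}]$, so that $B_N(K)=A_N(g_1,\dots,g_k)$. By (IW) we have $\|g_j\|_p\lesssim K^\rho$, with $p$ as in Corollary \ref{CorLp}. Also $f_j-g_j$ has no spectrum in $\fM_j(K)$. Telescoping and using Corollary \ref{CorLp} with $\rho$ small, we get
\[
\|A_N(f_1,\dots,f_k)-B_N(K)\|_1\lesssim K^{-c}.
\]
For each $N$, use this with the largest $K$ such that $N\in\D_K$. Each $K$ is used for $O(\log^2K)$ values of $N$. Summing both estimates over powers of $2$ yields
\begin{equation}\label{EqApprox}
\Big\|\sup_{N\in\D_K}|A_N(f_1,\dots,f_k)-B_N(K)|\Big\|_1\lesssim K^{-c}.
\end{equation}

Now let $\D^*:=\{\lfloor(1+c\eps)^i\rfloor:i\ge0\}$. This is a union of $O(1/\eps)$ sets $\D$ as above. Rounding $N$ down to $\D^*$ changes $A_N$ by at most $\eps/10$. Take $K$ of size $\eps^{-C}$. By \eqref{EqApprox}, outside a set of measure $\eps/2$ we have $|A_N-B_N(K)|\le\eps/10$ for all $N\in\D^*_K$. Only $\eps^{-O(1)}$ elements of $\D^*$ lie outside $\D^*_K$.

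By (V) and \eqref{EqSquare}, $\|V^3(F^\theta_{j,N,t}:N\in\D_K^*)\|_2\le\eps^{-O(1)}$ uniformly in $t$. The variation of a product of bounded sequences is controlled by the sum of their variations. So \eqref{EqModel} gives $\|V^3(B_N(K):N\in\D_K^*)\|_2\le\eps^{-O(1)}$. By Chebyshev's inequality, outside a set of measure $\eps/2$ the sequence $B_N(K)$ has at most $\eps^{-O(1)}$ jumps of size $\eps/2$. The jump bound for $A_N$ follows.
\end{proof}

\subsection{Widening the arcs}
\begin{proof}[Proof of Proposition \ref{PropWidth}]
For a given $N$, put
\[
\ell_j:=f_j^{\theta_j}[NL],\qquad b_j:=f_j^{\theta_j}[N/L]-\ell_j,\qquad b_j':=f_j^{\theta_j}[N/L']-\ell_j.
\]
Each frequency lies in the support of the multipliers of $b_j,b_j'$ for $O(\log L)$ values of $N$. Hence
\begin{equation}\label{EqBand}
\sum_N\big(\|b_j\|_2^2+\|b_j'\|_2^2\big)\lesssim\log L.
\end{equation}
By \eqref{EqBernstein}, $T_j^{P_j(n)}\ell_j=e(\theta_j\cdot P_j(n))\ell_j+O(1/L)$. Expand both averages multilinearly. Their difference is $O(1/L+\sum_{\emptyset\ne I\subset[k]}|Z_{N,I}|)$, where
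\[
Z_{N,I}:=\E_{n\in[N]^m}\,e\Big(\sum_{i\notin I}\theta_i\cdot P_i(n)\Big)\Big(\prod_{j\in I}T_j^{P_j(n)}b_j'-\prod_{j\in I}T_j^{P_j(n)}b_j\Big).
\]
Fix $I$, and let $E_N:=\{|Z_{N,I}|>\eps\}$, where $\eps=L^{-c_0}$ and $c_0$ is chosen last. Since $Z_{N,I}=O(1)$, it suffices to prove $\sum_N\mu(E_N)\lesssim L^{-c}$.

\emph{Step 1: $E_N$ is sparse in every box.} Let $\nu_j$ be the uniform measure on $\prod_i[N^{d_{j,i}}]$, acting through $T_j$, and let $\Theta_j:=\nu_j\nu_j^*$. We claim that
\begin{equation}\label{EqLocal}
\Big(\prod_{j\in I}\Theta_j\Big)|Z_{N,I}|(x)\lesssim L^{-c_1},\qquad\forall\,x\in X.
\end{equation}
Fix $x$, and identify the box $\prod_{j\in I}\prod_i[\pm CN^{d_{j,i}}]$ with a product of cyclic groups. On this finite system let $\tilde f_j(z):=f_j(T^zx)$ and $\tilde b_j(z):=b_j(T^zx)$, where $T^z:=\prod_{j\in I}T_j^{z_j}$. Let $\tilde b_j'-\tilde b_j$ be the image of $\tilde f_j$ under the multiplier $(\eta_{N/L'}-\eta_{N/L})(\cdot-\theta_j)$ in the variable $z_j$.

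This multiplier vanishes on $\fM_j(L)$. Indeed, both bumps equal $1$ on the arc around $\theta_j$, and the other fractions are at distance at least $L^{-2}$ from $\theta_j$. Telescope and apply Theorem \ref{ThmMajor}(ii) with $P_0=(P_i)_{i\notin I}$. We see that the analogue $\tilde Z$ of $Z_{N,I}$ satisfies $\E_z|\tilde Z(z)|\lesssim L^{-c}$.

The kernel of the multiplier has mass $O(1/L)$ outside $\prod_i[\pm N^{d_{j,i}}]$. So $\tilde Z(z)=Z_{N,I}(T^zx)+O(1/L)$ on the support of the kernel of $\prod_j\Theta_j$. The latter kernel is at most a constant times the uniform measure on the box. This proves \eqref{EqLocal}.

If $c_0\le c_1/2$, it follows that $(\prod_{j\in I}\Theta_j)1_{E_N}<\beta^{|I|}$ everywhere, where $\beta:=CL^{-c_1/2k}$.

\emph{Step 2: splitting $E_N$.} Write $I=\{j_1,\dots,j_r\}$. Define
\[
E^0:=E_N,\qquad E^s:=\{x\in E^{s-1}:\Theta_{j_s}1_{E^{s-1}}(x)>\beta\}.
\]
Then $\Theta_{j_r}\cdots\Theta_{j_1}1_{E_N}\ge\beta^r1_{E^r}$, so $E^r$ is empty. Hence $E_N$ is the union of the sets $E^{s-1}\setminus E^s$. Let $E$ be one of them, and let $j=j_s$. Then $\Theta_j1_E\le\beta$ on $E$. So for every $\xi_0\in\T^{D_j}$,
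\[
\big\|\E_{a\sim\nu_j}e(-a\cdot\xi_0)T_j^a1_E\big\|_2^2\le\|\nu_j1_E\|_2^2=\int1_E\,\Theta_j1_E\le\beta\mu(E).
\]
Thus $\sigma_{j,1_E}$ gives mass $O(\beta\mu(E))$ to every box with sides $cN^{-d_{j,i}}$. The set $\fM_j(H)$ is covered by $H^{O(1)}$ such boxes. Taking $H$ to be a small power of $1/\beta$ and using \eqref{EqWeyl}, we get
\[
\big\|\E_nT_j^{-P_j(n)}1_E\big\|_2^2\lesssim\big(H^{-c}+H^{O(1)}\beta\big)\mu(E)\lesssim L^{-c_2}\mu(E),
\]
where $c_2>0$ does not depend on $c_0$.

\emph{Step 3: summing over scales.} We have $|Z_{N,I}|\lesssim\E_nT_j^{P_j(n)}(|b_j|+|b_j'|)$. Integrate this over $E$ and apply Cauchy--Schwarz:
\[
\eps\mu(E)\lesssim\big(L^{-c_2}\mu(E)\big)^{1/2}\big(\|b_j\|_2+\|b_j'\|_2\big).
\]
With \eqref{EqBand} this gives $\sum_N\mu(E_N)\lesssim L^{2c_0-c_2}\log L$. It remains to take $c_0$ small.
\end{proof}

\subsection{Adding new fractions}
Let $p$ be as in Corollary \ref{CorLp}. For families of functions $\mathbf G_j=(G_j^\theta)_{\theta\in\cR_{2K}}$, define
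\[
W(\mathbf G_1,\dots,\mathbf G_k):=\sum_{\theta\in\cR_{2K}^k\setminus\cR_K^k}\mathfrak S(\theta)\prod_jG_j^{\theta_j},\qquad
[\mathbf G_j]:=1+\Big\|\sum_{\theta\in\cR_K}G_j^\theta\Big\|_p+\Big\|\sum_{\theta\in\cR_{2K}}G_j^\theta\Big\|_p.
\]
The first lemma says that $W$ is small on approximate eigenfunctions.

\begin{lemma}\label{LemSingle}
There is $C_2$ such that the following holds on every system. Let $H\ge1$. Suppose that $\|G_j^\theta\|_\infty\le H$ and $\|T_j^aG_j^\theta-e(a\cdot\theta)G_j^\theta\|_p\le(HK)^{-C_2}$ for all $j$, $\theta$ and all standard basis vectors $a$. Then
\[
\|W(\mathbf G_1,\dots,\mathbf G_k)\|_1\lesssim K^{-c}\prod_j[\mathbf G_j].
\]
\end{lemma}

\begin{proof}
Let $g_j$ and $g_j'$ be the sums of $G_j^\theta$ over $\cR_K$ and $\cR_{2K}$. Choose $N_0=\lceil(HK)^C\rceil$, and then choose $C_2$ much larger than $C$. For $n\in[N_0]^m$ we may replace $T_j^{P_j(n)}G_j^\theta$ by $e(\theta\cdot P_j(n))G_j^\theta$, with error $N_0^{O(1)}(HK)^{-C_2}$ in $L^p$. The resulting exponential sums equal $\mathfrak S(\theta)+O(K^k/N_0)$. Hence
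\[
\big\|A_{N_0}(g_1',\dots,g_k')-A_{N_0}(g_1,\dots,g_k)-W(\mathbf G_1,\dots,\mathbf G_k)\big\|_1\lesssim K^{-1}.
\]
At scale $N_0$, every $\theta\in\cR_{2K}\setminus\cR_K$ is at distance $\gtrsim K^{-2}$ from $\fM_j(K)$. By the hypothesis and Chebyshev's inequality, the spectral measure of $G_j^\theta$ then gives mass $O(K^4(HK)^{-2C_2})$ to $\fM_j(K)$. So $\sigma_{j,g_j'-g_j}(\fM_j(K))\le K^{-1}$. Now telescope, divide the $j$-th function by $[\mathbf G_j]$, and apply Corollary \ref{CorLp}.
\end{proof}

From now on fix $t\in[0,1]^m$ and drop it from the notation. All bounds are uniform in $t$.

\begin{lemma}\label{LemVariation}
For $r>2$, $\rho>0$ and $K'\in\{K,2K\}$, we have
\[
\Big\|V^r\Big(\sum_{\theta\in\cR_{K'}}F_{j,N}^\theta:N\in\D_K\Big)\Big\|_p\lesssim_{r,\rho}K^\rho.
\]
\end{lemma}

\begin{proof}
Write $\Pi[\fm]:=\sum_{\theta\in\cR_{K'}}\fm(\cdot-\theta)(T_j)$. The Euclidean kernel $\kappa_N$ of $\fm_N-\eta_{N/L}$ is a difference of two Schwartz bumps of width $N/L$, centred at points with $|x|_*\lesssim N$. Therefore
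\[
\int_{|x|_*\ge2|y|_*}|\kappa_N(x-y)-\kappa_N(x)|\,dx\lesssim\min\Big(1,\frac{L|y|_*}N,\frac N{|y|_*}\Big).
\]
The sum of the right side over $N\in\D$ is $O(\log L)$. By \eqref{EqSymbol} and the Calder\'on--Zygmund theorem, every finite sum $\sum\pm(\fm_N-\eta_{N/L})$ has $L^p$ multiplier norm $O(\log L)$. By (IW) and Khintchine's inequality, the square function of $\Pi[\fm_N-\eta_{N/L}]f_j$ is $O(K^\rho)$ in $L^p$. It remains to bound the variation of $\Pi[\eta_{N/L}]f_j$.

Let $Q:=(2K)!$. There are $O(K\log K)$ scales $N\le Q^2$ in $\D_K$. By the Rademacher--Menshov inequality, the variation over these scales is controlled by the first term and $O(\log K)$ square functions of increments over disjoint intervals of scales. A signed sum of such increments of $\eta_{N/L}$ is a Mikhlin multiplier of norm $O(1)$. So (IW) and Khintchine's inequality apply again.

For $N>Q^2$, the operator $\Pi[\eta_{N/L}]$ is the composition of $\Pi[\eta_{10Q}]$ with the operator in (V) at $M=N/L$. So this range follows from (V) and (IW).
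\end{proof}

\begin{proof}[Proof of Proposition \ref{PropHeight}]
Let $\mathbf F_{j,N}:=(F_{j,N}^\theta)_{\theta\in\cR_{2K}}$. By \eqref{EqModel} it suffices to show
\begin{equation}\label{EqGoalW}
\Big\|\sup_{N\in\D_K}|W(\mathbf F_{1,N},\dots,\mathbf F_{k,N})|\Big\|_1\lesssim K^{-c}.
\end{equation}
This supremum is at most $K^{O(1)}$ everywhere.

\emph{Step 1: stopping times.} Choose $\eps=K^{-C}$ so that changing every entry by at most $2\eps$ changes $W$ by $O(1/K)$. Fix $j$ and $x$. Let $N_{j,0}(x):=\min\D_K$. Let $N_{j,i+1}(x)$ be the least $N>N_{j,i}(x)$ in $\D_K$ such that
\[
\max_\theta\big|F_{j,N}^\theta(x)-F_{j,N_{j,i}(x)}^\theta(x)\big|>\eps.
\]
If there is none, put $N_{j,i+1}(x):=N_{j,i}(x)$.

By (V) and \eqref{EqSquare}, $\sum_\theta\|V^3(F_{j,N}^\theta:N\in\D_K)\|_2\le K^{O(1)}$. So we can choose a power of two $J=K^{O(1)}$ such that the points where some sequence moves more than $J$ times contribute $O(1/K)$ to \eqref{EqGoalW}. At the other points, each $\mathbf F_{j,N}$ is within $\eps$ of $\mathbf F_{j,N_{j,i}}$ for some $i\le J$.

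\emph{Step 2: making the stopping times almost invariant.} Let $N_1$ be a large power of $K$. Extend the system to $X\times\prod_j(\Z/N_1\Z)^{D_j}$, where $T_j$ acts on $X$ and also translates the $j$-th block $z_j\in[0,N_1)^{D_j}$. Put
\[
\tilde N_{j,i}(x,z):=N_{j,i}(T_j^{-z_j}x),\qquad\mathbf G_{j,i}(x,z):=\mathbf F_{j,\tilde N_{j,i}(x,z)}(x).
\]
By \eqref{EqBernstein},
\[
F_{j,N}^\theta(x)=e(z_j\cdot\theta)F_{j,N}^\theta(T_j^{-z_j}x)+O(N_1L/N),
\]
and the error is much smaller than $\eps$. Hence the conclusion of Step 1 holds for the $\mathbf G_{j,i}$, with $2\eps$ in place of $\eps$ and with exceptional sets of the same measure. So the left side of \eqref{EqGoalW} is at most
\begin{equation}\label{EqMax}
\Big\|\max_{0\le i_1,\dots,i_k\le J}|W(\mathbf G_{1,i_1},\dots,\mathbf G_{k,i_k})|\Big\|_1+O(1/K).
\end{equation}
For a standard basis vector $a$, we have $\tilde N_{j,i}\circ T_j^a=\tilde N_{j,i}$ outside a set of measure $1/N_1$. Therefore
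\[
\|T_j^aG_{j,i}^\theta-e(a\cdot\theta)G_{j,i}^\theta\|_p\lesssim N_1^{-1/p}+LK^{-\log K}.
\]
For $N_1$ large, every signed sum of at most $2J$ of the $\mathbf G_{j,i}$ satisfies the hypotheses of Lemma \ref{LemSingle} with $H=O(J)$.

\emph{Step 3: chaining.} For $0\le l\le\log_2J$, let $\mathcal I_{j,l}$ be the list of increments $\mathbf G_{j,(b+1)2^l}-\mathbf G_{j,b2^l}$ with $0\le b<J2^{-l}$. Let $\mathcal I_{j,-1}$ consist of $\mathbf G_{j,0}$ alone. Each $\mathbf G_{j,i}$ is a sum with at most one term from each list. So the maximum in \eqref{EqMax} is at most
\[
\sum_{l_1,\dots,l_k}\Big(\sum_{\mathbf H_j\in\mathcal I_{j,l_j}}|W(\mathbf H_1,\dots,\mathbf H_k)|^2\Big)^{1/2}
\lesssim\sum_{l_1,\dots,l_k}\E_\pm\Big|W\Big(\sum_{\mathcal I_{1,l_1}}\pm\mathbf H_1,\dots,\sum_{\mathcal I_{k,l_k}}\pm\mathbf H_k\Big)\Big|.
\]
Here we used Khintchine's inequality for $k$ independent families of signs.

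Now integrate and apply Lemma \ref{LemSingle}. The members of one list are at most $J$ increments over disjoint intervals of scales. So Khintchine's inequality, H\"older's inequality and Lemma \ref{LemVariation} give
\[
\E_\pm\Big[\sum_{\mathcal I_{j,l}}\pm\mathbf H_j\Big]\lesssim J^{\frac12-\frac1r}K^\rho.
\]
Thus the norm in \eqref{EqMax} is $O\big(K^{-c}(J^{\frac12-\frac1r}K^\rho\log K)^k\big)$. Neither $c$ nor $J$ depends on $r$ or $\rho$. Taking $r$ close to $2$ and $\rho$ small proves \eqref{EqGoalW}.
\end{proof}

\section{Concluding Remarks}\label{SecRemarks}
\begin{enumerate}
\item The proof identifies the limit. Let $f_j^\theta$ be the projection of $f_j$ onto the eigenspace of $T_j$ with frequency $\theta$. By \eqref{EqSquare}, \eqref{EqModel} and \eqref{EqApprox}, for $1$-bounded functions
\[
\Big\|\lim_{N\to\infty}A_N(f_1,\dots,f_k)-\sum_{\theta\in\cR_K^k}\mathfrak S(\theta)\prod_jf_j^{\theta_j}\Big\|_1\lesssim K^{-c}.
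\]
In particular, the limit is $\prod_j\int f_j$ when each action $T_j$ is totally ergodic.

\item Theorem \ref{ThmMajor} fails if \eqref{EqIndep} is weakened to linear independence of the polynomials themselves. Take $P_1=n^2$ and $P_2=n^2+n$. Let $f_1,f_2$ be unimodular eigenfunctions with frequencies $\pm1/(10N)$, and let $f_0=\overline{f_1f_2}$. Then $|\Lambda|\gtrsim1$, although for large $N$ these frequencies lie outside $\fM_j(N^{1/3})$.

\item We do not prove the full Furstenberg--Bergelson--Leibman conjecture. Theorem \ref{ThmBox} still applies when leading forms cancel. However, on functions which vary slowly at scale $N$, the pattern $(n^2,n^2+n)$ behaves like $(n^2,n^2)$, and major arcs do not control that pattern. Our argument also uses commutativity throughout Sections \ref{SecBox} and \ref{SecMajor}, so it does not cover nilpotent groups.

\item In the setting of Theorem \ref{ThmKMPWW}, the paper \cite{KMPWW} also proves lacunary $r$-variation inequalities for every $r>2$. For the larger class treated here we prove only the jump bound in Theorem \ref{ThmPointwise}.
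\end{enumerate}

\begin{thebibliography}{99}
\bibitem{Ber} V. Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam. Systems} 7 (1987).
\bibitem{BL96} V. Bergelson and A. Leibman. Polynomial extensions of van der Waerden's and Szemer\'edi's theorems. \emph{J. Amer. Math. Soc.} 9 (1996).
\bibitem{BL02} V. Bergelson and A. Leibman. A nilpotent Roth theorem. \emph{Invent. Math.} 147 (2002).
\bibitem{Bou} J. Bourgain. Pointwise ergodic theorems for arithmetic sets. \emph{Publ. Math. IH\'ES} 69 (1989).
\bibitem{Chr} M. Christ. Convolution, curvature, and combinatorics: a case study. \emph{Int. Math. Res. Not.} (1998), no. 19.
\bibitem{FK} N. Frantzikinakis and B. Kuca. Joint ergodicity for commuting transformations and applications to polynomial sequences. \emph{Invent. Math.} 239 (2025).
\bibitem{GT} B. Green and T. Tao. The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} 175 (2012). Erratum, 179 (2014).
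\bibitem{GMZ} J. Guo, C. Miao and G. Zhan. A multidimensional Szemer\'edi theorem in integers. arXiv:2605.06360.
\bibitem{HS} D. He and X. Shao. On the multidimensional polynomial Szemer\'edi theorem. arXiv:2611.17136.
\bibitem{IW} A. Ionescu and S. Wainger. $L^p$ boundedness of discrete singular Radon transforms. \emph{J. Amer. Math. Soc.} 19 (2006).
\bibitem{JSW} R. Jones, A. Seeger and J. Wright. Strong variational and jump inequalities in harmonic analysis. \emph{Trans. Amer. Math. Soc.} 360 (2008).
\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan and J. Wright. The multilinear circle method and a question of Bergelson. arXiv:2411.09478.
\bibitem{KMSZ} D. Kosz, M. Mirek, W. S{\l}omian and J. Zhang. Remarks on the Ionescu--Wainger multiplier theorem. arXiv:2606.12663.
\bibitem{KKS} A. Koutsogiannis, B. Kuca and W. Sun. Structure of 2-step nilpotent ergodic averages for distinct-degree polynomials. arXiv:2607.29368.
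\bibitem{KMT} B. Krause, M. Mirek and T. Tao. Pointwise ergodic theorems for non-conventional bilinear polynomial averages. \emph{Ann. of Math.} 195 (2022).
\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng. Quantitative concatenation for polynomial box norms. arXiv:2407.08636.
\bibitem{MSW} A. Magyar, E. M. Stein and S. Wainger. Discrete analogues in harmonic analysis: spherical averages. \emph{Ann. of Math.} 155 (2002).
\bibitem{MT} M. Mirek and B. Trojan. Discrete maximal functions in higher dimensions and applications to ergodic theory. \emph{Amer. J. Math.} 138 (2016).
\bibitem{Pel} S. Peluse. Bounds for sets with no polynomial progressions. \emph{Forum Math. Pi} 8 (2020).
\bibitem{PP} S. Peluse and S. Prendiville. Quantitative bounds in the nonlinear Roth theorem. \emph{Invent. Math.} 238 (2024).
\bibitem{PPS} S. Peluse, S. Prendiville and X. Shao. Bounds in a popular multidimensional nonlinear Roth theorem. \emph{J. Lond. Math. Soc.} 110 (2024).
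\bibitem{Zh} J. Zhang. Oscillatory integral operators along the paraboloid and applications. arXiv:2610.14841.
\end{thebibliography}

\end{document}
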